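\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\ep}{\varepsilon}
\newcommand{\T}{\mathbb{T}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sP}{\mathsf{P}}

\begin{document}
\title[Global compressible flows at high Reynolds number]
{Global solutions of the two-dimensional compressible Navier--Stokes system for Reynolds numbers up to any power of the inverse Mach number}
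\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the barotropic compressible Navier--Stokes system with constant viscosities on the two-dimensional torus, at Mach number $\ep$ and Reynolds number $1/\nu$.
We prove that, for every $k$, \emph{arbitrarily large} smooth data that are prepared to a sufficiently high order generate global smooth solutions whenever $\ep$ is small and $\nu\geqslant\ep^k$.
The same holds for flows set in motion from rest by a smooth force.
The solutions stay incompressible up to an error $\ep^{2-1/k}$, uniformly in time.
Earlier proofs for large data perturb a given incompressible flow and need $\ep$ to be exponentially small in the Reynolds number.
We use no such comparison, and control the sound through its wave action along particle paths.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
We study the barotropic compressible Navier--Stokes system on the torus $\T=\R^2/\mathbb{Z}^2$:
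\begin{equation}\label{eq:NS}
\begin{cases}
\partial_t\rho+\div(\rho u)=0,\\
\rho D_tu+\ep^{-2}\nabla P(\rho)=\nu\cL u+\rho f.
\end{cases}
\end{equation}
The unknowns are the density $\rho>0$, whose mean is one, and the velocity $u$.
Here $D_t=\partial_t+u\cdot\nabla$, and $f$ is a given force.
The pressure $P$ is smooth on $(0,\infty)$ with $P'(1)=1$.
The operator $\cL=\mu\Delta+(\mu+\lambda)\nabla\div$ has fixed coefficients with $\mu>0$ and $2\mu+\lambda>0$.
The two parameters are the Mach number $\ep$ and the inverse Reynolds number $\nu\in(0,1]$.
The change of variables
\begin{equation}\label{scaling}
(\rho,u)(t,x)\mapsto(\rho,\nu^{-1}u)(t/\nu,x)
\end{equation}
gives the same system with unit viscosity, sound speed $(\ep\nu)^{-1}$ and velocity of size $1/\nu$.
Small $\nu$ therefore means large data.

Two-dimensional incompressible flows are globally regular at every Reynolds number.
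Our aim is to determine how small the Mach number must be for compressible flows to share this property.
We show that, for suitably prepared data, an \emph{arbitrarily small power} of $\nu$ is enough.

We first review earlier work.
Global solutions near equilibrium were constructed by Matsumura--Nishida \cite{MN}, and in critical Besov spaces by Danchin \cite{Dan00}.
See Xu--Zhong \cite{XZ} for recent smallness conditions in the plane, and Danchin--Mucha \cite{DM} for large bulk viscosity.
On bounded time intervals, the limit $\ep\to0$ was justified by Klainerman--Majda \cite{KM}.
Kreiss \cite{Kr} showed that fast waves can be suppressed on such intervals by preparing the data so that their time derivatives are bounded.

For fixed $\nu$ and small $\ep$, global solutions with large, nearly incompressible data were obtained by Hagstrom--Lorenz \cite{HL} on $\T$ and by Hoff \cite{Ho}.
Danchin \cite{Dan02R,Dan02T} treated ill-prepared data in the whole space and on the torus.
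Fujii \cite{Fu} reached arbitrarily large data of critical regularity in the whole space.
All these proofs keep the solution close to one global incompressible solution.
Since incompressible flows can be unstable, this costs a factor that is at least exponential in the Reynolds number.
In \cite{Fu}, for example, the admissible Mach number contains the factor $(4C_0)^{-N_0}$, where $N_0$ counts the time intervals on which the incompressible solution is small. Already for a radial vortex, $N_0$ is at least proportional to $1/\nu$.
The method thus covers at best
\[
1/\nu\lesssim\log(1/\ep).
\]
Much higher Reynolds numbers have been reached near special stable flows, such as the Couette flow \cite{LWZ}.

Our data are prepared in the sense of \cite{Kr}.
\begin{df}
Smooth data $(\rho_0,u_0)$, with $\rho_0>0$ of mean one, are \emph{prepared to order $n$ with bound $B$} if the local solution of \eqref{eq:NS} with $f=0$ satisfies
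\[
\big\|\partial_t^j\big(\ep^{-2}(\rho-1),u\big)\big|_{t=0}\big\|_{C^n(\T)}\leqslant B,\qquad j=0,\dots,n.
\]
\end{df}
These derivatives are computed from the data by means of the equations. Our main result is the following.

\begin{thm}\label{thm:1}
For every $k\in\mathbb{N}$ there is $n\in\mathbb{N}$ with the following property.
For every $B\geqslant1$ there are $\ep_0>0$ and $C>0$ such that, if
\begin{equation}\label{regime}
0<\ep\leqslant\ep_0,\qquad \ep^k\leqslant\nu\leqslant1,
\end{equation}
and $(\rho_0,u_0)$ is prepared to order $n$ with bound $B$, then \eqref{eq:NS} with $f=0$ has a unique global smooth solution with these data.
For all $t\geqslant0$ it satisfies
\begin{gather}
\|\curl u\|_{L^\infty}\leqslant C,\qquad \|\nabla u\|_{L^\infty}\leqslant C\log(1/\ep),\label{main:1}\\
\|(\rho-1,\nabla\rho,\div u)\|_{W^{1,\infty}}\leqslant\ep^{2-\frac1k},\qquad
\sum_{j=0}^k\|D_t^ju\|_{W^{1,\infty}}\leqslant\ep^{-\frac1k}.\label{main:2}
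\end{gather}
\end{thm}

We deduce it from a statement in which no preparation appears.

\begin{thm}\label{thm:2}
For every $k\in\mathbb{N}$ there is $n\in\mathbb{N}$ with the following property.
For every $B\geqslant1$ there are $\ep_0>0$ and $C>0$ such that, if \eqref{regime} holds and $f\in C^\infty(\R\times\T)$ is supported in $[0,1]\times\T$ with $\|f\|_{C^n}\leqslant B$, then the solution of \eqref{eq:NS} with $(\rho,u)=(1,0)$ for $t\leqslant0$ is global and smooth, and satisfies \eqref{main:1} and \eqref{main:2}.
\end{thm}

For these bounds to hold, the order of preparation has to grow with $k$.

\begin{prop}\label{prop:sharp}
Let $P''(1)\neq-2$. For every $n$ there are $k$ and $B$ such that, for all small $\ep$ and $\nu=\ep^k$, some data prepared to order $n$ with bound $B$ generate no global smooth solution with $\|\nabla u\|_{L^\infty}\leqslant\ep^{-1/2}$ and $\|\rho-1\|_{L^\infty}\leqslant\ep$ for all $t\geqslant0$.
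\end{prop}

\begin{rem}
Let $\mathbb{P}$ be the projection onto divergence free fields, constants included, and let $\mathbb{Q}=I-\mathbb{P}$.
\begin{itemize}
\item[(1)] The vortical part of the data is arbitrary. Every smooth divergence free field equals $\mathbb{P}u_0$ for data prepared to any given order, and polynomially small perturbations of such data remain prepared (Lemma \ref{lemm:data}). No symmetry or stability is assumed.
\item[(2)] After \eqref{scaling}, with unit viscosity and sound speed $c$, Theorem \ref{thm:1} admits velocities of size $c^{1-\delta}$ for every $\delta>0$, in place of $\log c$. At size $c$ the Mach number is no longer small.
\item[(3)] The incompressible equation holds approximately for all time. With $w=\mathbb{P}u$ and $f=0$,
\[
\partial_tw+\mathbb{P}(w\cdot\nabla)w-\nu\mu\Delta w
=\mathbb{P}\big(\nu(\rho^{-1}-1)\cL u-(\curl u)(\mathbb{Q}u)^\perp\big).
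\]
By \eqref{eq:NS}, \eqref{main:1} and \eqref{main:2}, the right hand side is $O(\ep^{2-2/k})$ in $L^2$, uniformly in $t$. We do not claim that $w$ stays close to a single incompressible solution.
\item[(4)] Our results do not contain those of \cite{Fu}, which allow rough, ill-prepared data in the whole space at fixed Reynolds number. We need smooth prepared data, and we use that the acoustic frequencies of the torus are bounded below by a multiple of $1/\ep$. We do not compute $n$ or $\ep_0$.
\end{itemize}
\end{rem}

Let us outline the proof.
As long as $\|\nabla u\|_{L^\infty}$ is of logarithmic size, viscosity bounds every derivative by a power of $1/\ep$.
In turn, $\nabla u$ is controlled by the maximum principle for the potential vorticity, provided that the flow carries almost no sound.
The difficulty is that the energy estimate lets sound grow at the rate $\|\nabla u\|_{L^\infty}$, while viscosity may damp it only at the rate $\nu$.

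We identify the sound by its time frequency \emph{along particle paths}.
In this frame vortical motion is slow, whatever its spatial scale, and sound is fast.
At intermediate frequencies the Lagrangian equations are elliptic, so the solution is quadratically small there.
Because of this gap, the positive frequency part $\xi$ of the particle displacement solves the linearized equation up to a quadratic error.
The linearized pressure term is symmetric, so it does not change the \emph{wave action}
\[
\Im\int_{\T}\rho\,\overline{\xi}\cdot D_t\xi\,dx.
\]
The action and its viscous dissipation are positive after averaging in time, simply because $\xi$ has positive frequency.
It follows that sound of size $\ep^\alpha$ is in fact of size $\ep^{3\alpha/2-C}$, and hence smaller than every power of $\ep$.
Since frequency cutoffs in time look into the future, we close the argument by continuity in the amplitude of the force.

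Several of these ideas have a history.
Wave action comes from \cite{BG,AM}, and the freezing of fast degrees of freedom in finite-dimensional Hamiltonian systems is studied in \cite{BGG}.
The smoothness of particle paths in rough ideal flows goes back to Chemin \cite{Ch}, and our use of the Cauchy invariant follows \cite{ZF}.
The quadratic gain at elliptic frequencies is modelled on Bony's theorem \cite{Bo}.

Section \ref{sec:pre} introduces the notation for orders of magnitude.
Section \ref{sec:lin} treats frequency cutoffs in time, and Section \ref{sec:nonlin} contains the Sobolev estimates and the Lagrangian equations.
The a priori estimates are in Section \ref{sec:apriori}, and the results above are proved in Section \ref{sec:pf}.

All constants may depend on $\mu$, $\lambda$ and $P$. The symbol $C_k$ denotes exponents that depend only on $k$.
We write $\langle g\rangle=\int_{\T}g$, $\|g\|=\|g\|_{L^2(\T)}$ and $z^\perp=(-z_2,z_1)$. For a vector field $v$, $\nabla v$ is its Jacobian matrix.
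We also put $a=(\rho-1)/\ep$, and define $Q$ by $Q''(\rho)=P'(\rho)/\rho$ and $Q(1)=Q'(1)=0$.

\section{Preliminaries}\label{sec:pre}
We recall the classical local theory; see \cite{MN,Ka}.
\begin{lemm}\label{lemm:LWP}
Let $\ep,\nu>0$. For a smooth force and smooth data with positive density, \eqref{eq:NS} has a unique maximal smooth solution. It continues as long as $(\rho,u)$ is bounded in $H^3$ and $\rho$ is bounded away from zero. On compact subintervals of its lifespan, it depends continuously on the force in the $C^\infty$ topology.
\end{lemm}
We also use the logarithmic inequality (compare \cite{BKM})
\begin{equation}\label{log}
\|\nabla v\|_{L^\infty}\leqslant C\log(e/s)\|(\curl v,\div v)\|_{L^\infty}+Cs\|\nabla(\curl v,\div v)\|_{L^\infty}
\end{equation}
for $0<s\leqslant1$. It follows by splitting the Littlewood--Paley series at frequency $1/s$.

To avoid counting derivatives, we prove the main estimate for sequences.
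Fix $k$ and a sequence $(\ep_n,\nu_n)$ with $\ep_n\to0$ and $\ep_n^k\leqslant\nu_n\leqslant1$. We usually drop the index $n$.
Fix also $0<\beta_0<1/16$ and put
\[
\ell=\nu^{1/2},\qquad \Lambda=\log^2(1/\ep),\qquad \tau=\ep^{\beta_0},\qquad \kappa=k+2.
\]

\begin{df}
A \emph{window} is a set $\{|t-t_0|\leqslant L\tau\}\times\T$, with $L$ independent of $n$.
A \emph{family} $g$ is a collection of smooth functions of $(t,y)$, indexed by $n$ and $t_0\in\R$, and defined on each window for large $n$.
We write $g\in\cO^\alpha$ if, for all $m\geqslant0$, $L>0$ and $\delta>0$,
\[
\sup_{t_0\in\R}\ \sup_{|t-t_0|\leqslant L\tau}\|(\ell\nabla)^mg(t)\|_{L^\infty}\leqslant\ep^{\alpha-\delta}\qquad\text{for all large }n.
\]
A family is \emph{negligible} if it lies in every $\cO^\alpha$, and $g\equiv g'$ means that $g-g'$ is negligible.
It is \emph{$\beta$-slow} if $\partial_t^jg\in\cO^{-j\beta}$ for all $j\geqslant0$.
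It is \emph{tame} if $\ep^Cg$ is $\kappa$-slow for some $C$.
\end{df}

\begin{lemm}\label{lemm:order}
\begin{itemize}
\item[(1)] We have $\cO^\alpha\cdot\cO^{\alpha'}\subset\cO^{\alpha+\alpha'}$ and $\nabla\cO^\alpha\subset\cO^{\alpha-k/2}$.
\item[(2)] The operator $\Delta^{-1}\div$ preserves $\cO^\alpha$. If $\curl v$, $\div v$ and $\langle v\rangle$ are in $\cO^\alpha$, then so are $v$ and $\nabla v$.
\item[(3)] Let $g$ be tame, and let its $L^2$ norm on each window be $O(\ep^\alpha)$, uniformly in $t_0$. Then $\partial_t^jg\in\cO^{\alpha-(j+1)\kappa}$ for all $j$. In particular, all derivatives of a tame negligible family are negligible.
\end{itemize}
\end{lemm}
\begin{proof}
Part (1) follows from the Leibniz rule and $\ell\geqslant\ep^{k/2}$.
For (2), note that $\Delta^{-1}\div$ has an integrable kernel on $\T$, and apply \eqref{log} with $s=\ell$ to $(\ell\nabla)^mv$.
For (3), use the variables $(t/\ep^\kappa,y/\ell)$. In these variables the $L^2$ norm of $g$ is $O(\ep^{\alpha-\kappa})$, and each $C^M$ norm is $O(\ep^{-C})$ with $C$ independent of $M$. Interpolate between these bounds on unit cubes, taking $M$ arbitrarily large.
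\end{proof}

\section{Linear analysis}\label{sec:lin}
Let $\chi\in C_c^\infty(-2,2)$ be even, with $0\leqslant\chi\leqslant1$ and $\chi=1$ on $[-1,1]$.
For $\beta_0<\beta<\beta'$, let $\sS_\beta$ and $\sP_{\beta,\beta'}$ be the Fourier multipliers in $t$ that multiply $e^{i\sigma t}$ by
\[
\chi(\ep^\beta\sigma)\qquad\text{and}\qquad
\mathbf{1}_{\{\sigma>0\}}\big(\chi(\ep^{\beta'}\sigma)-\chi(\ep^\beta\sigma)\big),
\]
respectively. We put
\[
\sP=\sP_{1/2,\,\kappa+2}.
\]
A dyadic decomposition shows that the kernels have $L^1$ norm $O(\log(1/\ep))$.
Since $\beta>\beta_0$, their restrictions to $|t|\geqslant\tau/2$ are smaller than every power of $\ep$ in each $W^{j,1}$.

Families are controlled only on windows. We therefore multiply each kernel by $\chi(2t/\tau)$, without changing the notation.
The resulting operators commute with derivatives and preserve tameness.
On a given window, their action on a tame family differs negligibly from that of the exact multipliers on the family cut off to a larger window.
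Hence identities between symbols remain true modulo negligible families.

\begin{lemm}\label{lemm:mult}
Let $g$ be tame and $\beta>\beta_0$.
\begin{itemize}
\item[(1)] The operators $\sS_\beta$ and $\sP_{\beta,\beta'}$ preserve $\cO^\alpha$. Moreover,
\[
g\in\cO^\alpha\ \Rightarrow\ \partial_t^j\sS_\beta g\in\cO^{\alpha-j\beta},\qquad
\partial_t^jg\in\cO^\alpha\ \Rightarrow\ (1-\sS_\beta)g\in\cO^{\alpha+j\beta}.
\]
\item[(2)] If $b$ is $\beta$-slow and $\beta'>\beta$, then $\sS_{\beta'}b\equiv b$. In particular, $(1-\sS_{1/2})g\equiv2\Re\sP g$ if $g$ is real.
\item[(3)] Let $b$ be $\beta$-slow, and let $A_1,A_2$ be linear combinations of the identity and the above operators. If the supports of their symbols are at distance at least $\ep^{-\beta'}$ for some $\beta'>\beta$, then $A_1(b\,A_2g)\equiv0$.
\end{itemize}
\end{lemm}
\begin{proof}
Part (1) follows from the kernel bounds and Bernstein's inequalities in $t$.
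By (1), $(1-\sS_{\beta'})b\in\cO^{j(\beta'-\beta)}$ for every $j$. This proves the first claim of (2), and the second follows because $\sS_{\kappa+2}g\equiv g$.
For (3), replace $b$ by $\sS_{\beta''}b$ with $\beta<\beta''<\beta'$. For the exact multipliers the expression then vanishes, by the supports of the Fourier transforms.
\end{proof}

\begin{lemm}\label{lemm:pos}
Let $G$ be tame and supported in $|t-t_0|\leqslant\tau$. If $(1-\sP)G\in\cO^\gamma$, then, for large $n$,
\[
\Im\iint\overline{G}\,\partial_tG\,dy\,dt\geqslant\ep^{-1/2}\iint|G|^2\,dy\,dt-\ep^{2\gamma-C_k}.
\]
\end{lemm}
\begin{proof}
By Lemma \ref{lemm:order} (3), the norm of $(1-\sP)G$ in $H^1(\R;L^2)$ is at most $\ep^{\gamma-C_k}$. The same is true with the exact multiplier, whose symbol vanishes for $\sigma\leqslant\ep^{-1/2}$. Hence
\[
\int_{\sigma\leqslant\ep^{-1/2}}(\ep^{-1/2}-\sigma)\|\widehat G(\sigma)\|^2\,d\sigma\leqslant\ep^{2\gamma-C_k}.
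\]
By Plancherel's theorem, $\Im\iint\overline G\,\partial_tG=\frac1{2\pi}\int\sigma\|\widehat G(\sigma)\|^2d\sigma$, and the claim follows.
\end{proof}

\section{Nonlinear estimates}\label{sec:nonlin}
We begin with a Sobolev estimate for fixed parameters. The cross term in its proof is the classical one of \cite{MN,Ka}.

\begin{lemm}\label{lemm:Sob}
There are constants $c>0$ and $c_m,C_m>0$ $(m\geqslant1)$ such that the following holds.
Let $0<\nu\leqslant1\leqslant\Lambda$ and $\ep\Lambda\leqslant c_m$. Let $f$ be smooth and supported in $[0,1]\times\T$, with $\|f\|_{C^m}\leqslant\Lambda$.
Suppose that the solution at rest for $t\leqslant0$ satisfies $\|\nabla(a,u)\|_{L^\infty}\leqslant\Lambda$ on an interval $[0,T']$. Then, on this interval,
\begin{equation}\label{Sob}
\|(a,u)\|_{L^\infty}\leqslant C\Lambda,\qquad
\|\nabla^m(a,u)(t)\|\leqslant C_m\Lambda^{m+1}\nu^{-m/2}e^{-c\nu t}.
\end{equation}
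\end{lemm}
\begin{proof}
The first bound follows from $\langle a\rangle=0$ and $|\langle\rho u\rangle|\leqslant\int\|f\|_{L^\infty}dt$.
In particular $\|\rho-1\|_{W^{1,\infty}}\leqslant C\ep\Lambda$ is small. The equations read
\[
D_ta+\frac{\rho}{\ep}\div u=0,\qquad
D_tu+\frac{P'(\rho)}{\ep\rho}\nabla a=\frac{\nu}{\rho}\cL u+f.
\]
Define
\[
E_m=\sum_{|\gamma|=m}\int\Big(\frac{P'(\rho)}{\rho}|\partial^\gamma a|^2+\rho|\partial^\gamma u|^2\Big)dx,\qquad
G_m=\sum_{|\gamma|=m-1}\int\partial^\gamma u\cdot\nabla\partial^\gamma a\,dx,
\]
with multi-indices counted with multiplicity.
In $E_m'$, the singular terms of top order add up to
\[
-\frac2\ep\int P'(\rho)\div(\partial^\gamma a\,\partial^\gamma u)\,dx=2\int P''(\rho)\,\partial^\gamma a\,\nabla a\cdot\partial^\gamma u\,dx.
\]
The commutators in the first order terms are bounded in $L^2$ by $C\Lambda\|\nabla^m(a,u)\|$, by the Moser inequalities.
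In the viscous term we integrate by parts once and use
\[
\big\|\nabla^{m-1}\big((\rho^{-1}-1)\cL u\big)\big\|\leqslant C\ep\Lambda\big(\|\nabla^{m+1}u\|+\|\nabla^ma\|\big).
\]
This gives
\[
E_m'+c\nu\|\nabla^{m+1}u\|^2\leqslant C\Lambda\|\nabla^m(a,u)\|^2+C\|f\|_{H^m}^2.
\]
Next, $\ep\partial_ta=-\div u-\ep\div(au)$ and $\ep\partial_tu=-\nabla a+R$, where
\[
\|\nabla^{m-1}R\|\leqslant C\ep\big(\Lambda\|\nabla^m(a,u)\|+\nu\|\nabla^{m+1}u\|+\|f\|_{H^m}\big).
\]
Therefore
\[
\ep G_m'+\tfrac12\|\nabla^ma\|^2\leqslant C\|\nabla^mu\|^2+C\ep^2\nu^2\|\nabla^{m+1}u\|^2+C\|f\|_{H^m}^2.
\]
Let $\widetilde E_m=E_m+C'\ep\Lambda G_m$ with $C'$ large. If $c_m$ is small, $\widetilde E_m$ is comparable to $\|\nabla^m(a,u)\|^2$.
We add the two differential inequalities and interpolate $\|\nabla^mu\|$ between $\|\nabla u\|$ and $\|\nabla^{m+1}u\|$, to obtain
\begin{equation}\label{Em}
\widetilde E_m'+\Lambda\widetilde E_m\leqslant C\Lambda^m\nu^{1-m}\|\nabla u\|^2+C\Lambda\|f\|_{H^m}^2.
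\end{equation}

For $t\geqslant1$, the energy $E_0=\int(\frac12\rho|u-\langle\rho u\rangle|^2+\ep^{-2}Q(\rho))\,dx$ satisfies $E_0'+c\nu\|\nabla u\|^2\leqslant0$. By Poincar\'e's inequality, $E_0\leqslant C\widetilde E_1$.
Using \eqref{Em} with $m=1$, we see that $E_0+c'\nu\Lambda^{-1}\widetilde E_1$ decays at a rate $c\nu$ if $c'$ is small.
Hence $\|\nabla u(t)\|^2\leqslant C\Lambda^3\nu^{-1}e^{-c\nu t}$ for all $t\in[0,T']$.
Inserting this into \eqref{Em} gives \eqref{Sob}.
\end{proof}

We return to the sequence of Section \ref{sec:pre}. Until the end of Section \ref{sec:apriori} we make two assumptions, in which $J=J(k)$ will be chosen later.
\begin{itemize}
\item[{\bf (A1)}] The force $f_n$ is smooth and supported in $[0,1]\times\T$, and $\|f_n\|_{C^n}\leqslant B_n$ with $1\leqslant B_n\leqslant\log\log(1/\ep_n)$.
\item[{\bf (A2)}] The solution at rest for $t\leqslant0$ is global and smooth, and for all $t$,
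\begin{equation}\label{boot}
\|\nabla(a,u)\|_{L^\infty}\leqslant\Lambda,\qquad \|D_t^Ju\|_{L^\infty}\leqslant\ep^{-1}.
\end{equation}
\end{itemize}
Put $T=\Lambda/\nu$. Since $e^{-c\Lambda}$ is smaller than every power of $\ep$, \eqref{Sob} shows that
\begin{equation}\label{late}
\nabla(a,u)\text{ and }D_tu\text{ are negligible for }t\geqslant T/2.
\end{equation}

For $t_0\in\R$, let $X=X_{t_0}$ be the flow defined by $\partial_tX=u(t,X)$ and $X(t_0,y)=y$. We introduce the families
\begin{gather*}
Y=X-y,\qquad v=\partial_tY,\qquad F=I+\nabla Y,\qquad V=\nabla v,\qquad \varrho=\rho(t_0,\cdot),\\
W=(W_1,W_2,W_3,W_4)=(\tau^{-1}Y,\ \tau^{-1}\nabla Y,\ v,\ V).
\end{gather*}
Then $\rho\circ X=\varrho/\det F$ and $(\nabla u)\circ X=VF^{-1}$.

\begin{lemm}\label{lemm:W}
We have $(a,u,\nabla a,\nabla u)\in\cO^0$, $\varrho-1\in\cO^1$ and $W\in\cO^0$.
\end{lemm}
\begin{proof}
Let $U=(a,u)$ and $M>m+1$. The Gagliardo--Nirenberg inequality and \eqref{Sob} give, with $\vartheta=m/(M-1)$,
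\[
\|\nabla^{m+1}U\|_{L^\infty}\leqslant C\|\nabla U\|_{L^\infty}^{1-\vartheta}\|\nabla^{M+1}U\|^{\vartheta}
\leqslant C\Lambda^{C}\nu^{-\frac m2\cdot\frac{M+1}{M-1}}.
\]
Since $M$ is arbitrary and $\nu\geqslant\ep^k$, the first two claims follow.
Next, $\partial_tF=((\nabla u)\circ X)F$ and $F(t_0)=I$. We apply $(\ell\nabla)^m$ and argue by induction on $m$, using Gronwall's inequality and $\tau\Lambda\to0$. This gives $F-I\in\cO^{\beta_0}$.
The chain rule then gives $v,V\in\cO^0$, and integration in time gives $Y\in\cO^{\beta_0}$.
\end{proof}

We call $N(W)$ an \emph{admissible expression} if it is a finite sum of products of factors of the following kinds:
\begin{itemize}
\item components of $(\ell\nabla)^mW$;
\item $\Phi(I+\tau W_2,\varrho)$, with $\Phi$ smooth near $(I,1)$;
\item components of $(\partial_{t,x}^\gamma f)(t,y+\tau W_1)$;
\item time independent families in $\cO^0$.
\end{itemize}
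This class is closed under $\ell\nabla$. The linearization $N'(W)$ is a differential operator in $\ell\nabla$ with admissible coefficients.
If $\Phi(I,1)=0$, then $\tau^{-1}\Phi(F,\varrho)$ is admissible, because $\varrho-1\in\cO^1$.

\begin{lemm}\label{lemm:Taylor}
Let $N$ be admissible, $\widetilde W\in\cO^0$, and $W-\widetilde W\in\cO^\alpha$ with $\alpha\geqslant0$.
Then $N(\widetilde W)\in\cO^0$, $N(W)-N(\widetilde W)\in\cO^\alpha$, and
\[
N(W)-N(\widetilde W)-N'(\widetilde W)(W-\widetilde W)\in\cO^{2\alpha}.
\]
If $\widetilde W$ is $\beta$-slow, then so are $N(\widetilde W)$ and the coefficients of $N'(\widetilde W)$.
\end{lemm}
\begin{proof}
On the segment from $\widetilde W$ to $W$, the argument of $\Phi$ tends uniformly to $(I,1)$. The claims follow from (A1), the chain rule and Taylor's formula with integral remainder.
\end{proof}

We need the Lagrangian equations in two forms. Let $\mathbb{S}(M)=\mu(M-M^T)+(2\mu+\lambda)(\tr M)I$, so that $\cL u=\div\mathbb{S}(\nabla u)$. The first form is the conservative one:
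\begin{equation}\label{Lag}
\begin{gathered}
\varrho\,\partial_t^2Y=\div\Sigma+\varrho f(t,X),\\
\Sigma=\Big(-\ep^{-2}P\big(\varrho/\det F\big)I+\nu\,\mathbb{S}(VF^{-1})\Big)\cof F.
\end{gathered}
\end{equation}
The second form displays the ellipticity at intermediate time frequencies.

\begin{lemm}\label{lemm:sys}
The family $W$ is $\kappa$-slow. There are admissible expressions $N_i=N_i(W)$ such that
\begin{align}
\partial_t(\curl v+\tau N_1)&=N_2,\label{sys:1}\\
\nabla(\div v+\tau N_3)&=\ep^2(\partial_t^2N_4+\partial_tN_5),\label{sys:2}\\
\partial_t\langle v+\tau N_6\rangle&=\langle N_7\rangle.\label{sys:3}
\end{align}
In \eqref{sys:2}, $\div v+\tau N_3=(P'(\rho)\div u)\circ X$.
\end{lemm}
\begin{proof}
Since $\ep^2\Sigma$ is admissible and $\ep^\kappa\leqslant\ep^2\ell^2$, \eqref{Lag} shows that $\ep^\kappa\partial_tW$ is admissible. By induction so is $(\ep^\kappa\partial_t)^jW$, which proves the first claim.

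Let $H=\ep^{-2}Q'(\rho)\circ X$ and $\mathcal G=(\nu\rho^{-1}\cL u+f)\circ X$. The viscous part of $\mathcal G$ is $\ell$ times an admissible expression, so both $\mathcal G$ and $\nabla\mathcal G$ are admissible. The momentum equation is
\begin{equation}\label{Weber}
F^T\partial_tv+\nabla H=F^T\mathcal G.
\end{equation}
Since $\partial_tF=V$, its curl is
\[
\partial_t\sum_i(F_{i2}V_{i1}-F_{i1}V_{i2})=\sum_i(F_{i2}\partial_1\mathcal G_i-F_{i1}\partial_2\mathcal G_i).
\]
The sum on the left equals $\curl v$ when $F=I$, so this is \eqref{sys:1}.

The mass equation gives
\[
-\ep^2\partial_tH=P'(\varrho/\det F)\tr(VF^{-1})=\div v+\tau N_3.
\]
We differentiate \eqref{Weber} in time and use $F^T\partial_tv=\partial_t(F^Tv)-V^Tv$. This gives \eqref{sys:2} with $N_4=F^Tv$ and $N_5=-V^Tv-F^T\mathcal G$.
Finally, \eqref{sys:3} is the mean of \eqref{Lag}.
\end{proof}

\section{A priori estimates}\label{sec:apriori}
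All families in this section are tame, by Lemma \ref{lemm:sys}. We first establish the frequency gap.

\begin{lemm}\label{lemm:gap}
Let $2\beta_0\leqslant\beta<7/8$ and $\alpha\geqslant0$. If $(1-\sS_\beta)W\in\cO^\alpha$, then
\[
(\sS_{\beta''}-\sS_{\beta'})W\in\cO^{2\alpha+\beta_0}\qquad\text{whenever }\beta<\beta'<\beta''<7/8.
\]
\end{lemm}
\begin{proof}
Call these operators $\sS_{\beta''}-\sS_{\beta'}$ \emph{bands}. Suppose that $\Pi W\in\cO^r$ for every band $\Pi$. This is true for $r=0$. Put $r'=\min\{r,2\alpha\}$. It suffices to show that $\Pi W\in\cO^{r'+\beta_0}$ for every band, since finitely many repetitions then give the result.

The family $W_s=\sS_\beta W$ is $\beta$-slow. For admissible $N$, Lemma \ref{lemm:Taylor} gives
\[
N(W)=N(W_s)+N'(W_s)(W-W_s)+\cO^{2\alpha}.
\]
Given $\Pi$, choose a band $\widetilde\Pi$ with a strictly smaller lower exponent and a strictly larger upper exponent. By Lemma \ref{lemm:mult} (2) and (3),
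\[
\Pi N(W_s)\equiv0,\qquad \Pi\big(N'(W_s)(W-W_s)\big)\equiv\Pi\big(N'(W_s)\widetilde\Pi W\big).
\]
Hence $\Pi N(W)\in\cO^{r'}$.

We now apply $\Pi$ to \eqref{sys:1}--\eqref{sys:3}. We have $\Pi g\equiv(1-\sS_\beta)\Pi g\equiv\sS_{7/8}\Pi g$. So by Lemma \ref{lemm:mult} (1), removing a time derivative raises the order by $\beta$, and applying one lowers it by at most $7/8$. Multiplication by $\tau$ raises the order by $\beta_0$.
Thus \eqref{sys:1} and \eqref{sys:3} give $\Pi\curl v,\ \Pi\langle v\rangle\in\cO^{r'+\beta_0}$.
Since $\langle\div v\rangle=0$, \eqref{sys:2} means that
\[
\div v=-\tau(N_3-\langle N_3\rangle)+\ep^2\Delta^{-1}\div(\partial_t^2N_4+\partial_tN_5).
\]
As $2-7/4>\beta_0$, we obtain $\Pi\div v\in\cO^{r'+\beta_0}$.
By Lemma \ref{lemm:order} (2), $\Pi v$ and $\Pi V$ are in $\cO^{r'+\beta_0}$.
Finally, $\partial_t(W_1,W_2)=\tau^{-1}(v,V)$ and $\beta\geqslant2\beta_0$, so the same holds for $\Pi W_1$ and $\Pi W_2$.
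\end{proof}

Next we show that $\sP$ linearizes every admissible expression.

\begin{lemm}\label{lemm:linearize}
Suppose that $(1-\sS_{1/2})W\in\cO^\alpha$ with $\alpha\geqslant0$. Then $\sP W\in\cO^\alpha$ and
\begin{equation}\label{down}
(1-\sS_\beta)W\in\cO^\alpha\qquad\text{for all }2\beta_0<\beta\leqslant1/2.
\end{equation}
Moreover, for every admissible $N$ and every $\frac14$-slow family $b$,
\begin{gather}
\sP N(W)-N'(W)\sP W\in\cO^{2\alpha},\label{lin:1}\\
(1-\sP)\big(b\,N(W)\,\sP W\big)\in\cO^{2\alpha}.\label{lin:2}
\end{gather}
\end{lemm}
\begin{proof}
Suppose that $(1-\sS_\beta)W\in\cO^r$ for all $\beta$ in the range of \eqref{down}, as is true for $r=0$.
For $2\beta_0<\beta'<1/2$, Lemma \ref{lemm:gap} with some $\beta\in(2\beta_0,\beta')$ gives
\[
(1-\sS_{\beta'})W=(\sS_{1/2}-\sS_{\beta'})W+(1-\sS_{1/2})W\in\cO^{\min\{2r+\beta_0,\alpha\}}.
\]
Finitely many repetitions prove \eqref{down}. In particular $\sP W\equiv\sP(1-\sS_{1/4})W\in\cO^\alpha$.

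Put $W_s=\sS_{1/4}W$ and $W_+=\sP_{3/4,\kappa+1}W$. Then $W-W_s$ and $W_+$ are in $\cO^\alpha$.
Lemma \ref{lemm:gap} with $\beta=1/8$ gives $(\sS_{3/4}-\sS_{1/4})W\in\cO^{2\alpha}$. Since $\sS_{\kappa+1}W\equiv W$, it follows that
\[
W=W_s+W_++\overline{W_+}+\cO^{2\alpha},\qquad \sP W=W_++\cO^{2\alpha}.
\]
By Lemma \ref{lemm:mult}, every real $\frac14$-slow family $b'$ satisfies
\[
\sP b'\equiv0,\qquad \sP(b'W_+)\equiv b'W_+,\qquad \sP(b'\overline{W_+})\equiv0,
\]
and by linearity so does every complex one. (The last relation is the conjugate of $\overline{\sP}(b'W_+)\equiv0$, which is proved as in Lemma \ref{lemm:mult} (3).)
We apply $\sP$ to
\[
N(W)=N(W_s)+N'(W_s)(W_++\overline{W_+})+\cO^{2\alpha}
\]
and obtain $\sP N(W)=N'(W_s)W_++\cO^{2\alpha}$. The coefficients of $N'(W)-N'(W_s)$ are in $\cO^\alpha$, so \eqref{lin:1} follows.
Likewise $bN(W)\sP W=bN(W_s)W_++\cO^{2\alpha}$, which gives \eqref{lin:2}.
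\end{proof}

The following estimate of the wave action is the key step.

\begin{lemm}\label{lemm:action}
If $(1-\sS_{1/2})W\in\cO^\alpha$ with $\alpha\geqslant0$, then $(1-\sS_{1/2})W\in\cO^{3\alpha/2-C_k}$. The exponent $C_k$ does not depend on $\alpha$, $\beta_0$ or $J$.
\end{lemm}
\begin{proof}
Let $K$ be the truncated kernel of $\sP$, and define the complex vector field
\[
\xi(t,x)=\int K(s)\big(X_t(t-s,x)-x\big)\,ds.
\]
It does not depend on any base time. For every $t_0$, the group property of the flow gives
\[
\xi(t,X_{t_0}(t,y))=\sP Y-\Big(\int K\Big)Y\equiv Z,\qquad Z:=\sP Y.
\]
The field $\xi$ vanishes for $t\leqslant-\tau$. For $t\geqslant T-1$ it is negligible, by \eqref{late} and Lemma \ref{lemm:mult} (1), because $\partial_t^2Y=(D_tu)\circ X$. Define
\begin{gather*}
\mathcal A(t)=\Im\int\rho\,\overline\xi\cdot D_t\xi\,dx,\\
\mathcal D(t)=\Im\int\Big(\mu\,\overline{\curl\xi}\,D_t\curl\xi+(2\mu+\lambda)\,\overline{\div\xi}\,D_t\div\xi\Big)dx.
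\end{gather*}

\emph{Step 1: the derivative of $\mathcal A$.}
We apply $\sP$ to \eqref{Lag} and use \eqref{lin:1} for $\ep^2\Sigma$ and $f(t,X)$:
\begin{equation}\label{Zeq}
\varrho\,\partial_t^2Z=\div\big(\Sigma_F[\nabla Z]+\Sigma_V[\nabla\partial_tZ]+e_1\big)+\varrho\,(\nabla f)(t,X)Z+e_2.
\end{equation}
Here $\Sigma_F$ and $\Sigma_V$ are the partial derivatives of $\Sigma$ at the solution, and $e_1,e_2\in\cO^{2\alpha-2}$.
At $t=t_0$ we have $X=y$ and $F=I$. Up to negligible errors,
\[
\mathcal A'(t_0)=\Im\int\varrho\,\overline Z\cdot\partial_t^2Z\,dy.
\]
We insert \eqref{Zeq} and integrate by parts.

The pressure part of $\Sigma$ is the $F$-gradient of $\ep^{-2}\Psi(y,\det F)$, where $\partial_s\Psi(y,s)=-P(\varrho(y)/s)$. Its contribution to $\Sigma_F$ is thus a real symmetric Hessian, and it adds \emph{nothing} to the imaginary part.

The viscous part of $\Sigma_F[\nabla Z]$ is bounded by $C\nu\Lambda|\nabla Z|$. Moreover, $\Sigma_V[\nabla\partial_tZ]=\nu\mathbb{S}(\nabla\partial_tZ)$ at $t=t_0$. We also have $\nabla D_t\xi=D_t\nabla\xi+\nabla\xi\nabla u$ and
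\[
\nabla\overline\xi:\mathbb{S}(\nabla\eta)=\mu\,\overline{\curl\xi}\,\curl\eta+(2\mu+\lambda)\,\overline{\div\xi}\,\div\eta
\]
for every vector field $\eta$. Finally, $Z$ and $\nabla Z$ are in $\cO^\alpha$. Since $t_0$ is arbitrary, we obtain for all $t$ and large $n$
\begin{equation}\label{action}
|\mathcal A'+\nu\mathcal D|\leqslant C\Lambda\big(\nu\|\nabla\xi\|^2+\mathbf 1_{[0,1]}(t)\|\xi\|^2\big)+\ep^{3\alpha-3}.
\end{equation}

\emph{Step 2: positivity.}
Choose a real $\psi\in C_c^\infty(-1,1)$ with $\sum_{i\in\mathbb{Z}}\psi^2(s-i)=1$, and put
\[
\psi_i(t)=\psi(t/\tau-i),\qquad \Theta=\sum_{-1\leqslant i\tau\leqslant T}\psi_i^2,\qquad \phi(t)=\pi-\arctan t.
\]
Let $w$ be $\phi$ or $-\phi'=(1+t^2)^{-1}$. Let $g$ be $\curl\xi$, $\div\xi$ or a component of $\rho^{1/2}\xi$. With the base time $t_0=i\tau$, set
\[
G=\psi_i\,w^{1/2}(\det F)^{1/2}\,g\circ X.
\]
Real factors pass through the imaginary part, so
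\[
\Im\iint\psi_i^2w\,\overline g\,D_tg\,dx\,dt=\Im\iint\overline G\,\partial_tG\,dy\,dt.
\]
Up to a negligible error, $G$ is a sum of terms $bN(W)\sP W$ as in \eqref{lin:2}, with $b=\psi_iw^{1/2}$. So Lemma \ref{lemm:pos} applies with $\gamma=2\alpha$.
We sum over the at most $\ep^{-k-2}$ values of $i$ and use $\|\nabla\xi\|^2=\|\curl\xi\|^2+\|\div\xi\|^2$:
\begin{equation}\label{Garding}
\int\Theta\,(-\phi'\mathcal A+\nu\phi\mathcal D)\,dt
\geqslant c\,\ep^{-1/2}\int\Theta\Big(\frac{\|\xi\|^2}{1+t^2}+\nu\|\nabla\xi\|^2\Big)dt-\ep^{4\alpha-C_k}.
\end{equation}

\emph{Step 3: conclusion.}
We have $\int(\Theta\phi\mathcal A)'\,dt=0$, and $\xi$ is negligible on the support of $\Theta'$. By \eqref{action}, the left hand side of \eqref{Garding} is therefore at most
\[
C\Lambda\int\Theta\big(\nu\|\nabla\xi\|^2+\mathbf 1_{[0,1]}\|\xi\|^2\big)dt+\ep^{3\alpha-C_k}.
\]
Since $\Lambda\ll\ep^{-1/2}$, this integral is absorbed by the right hand side of \eqref{Garding}. As $T\leqslant\ep^{-k-1}$, we get
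\[
\int_{-\infty}^{T-1}\|\xi\|^2\,dt\leqslant\ep^{3\alpha-C_k}.
\]
Thus the $L^2$ norm of $Z$ on every window is $O(\ep^{3\alpha/2-C_k})$. By Lemma \ref{lemm:order},
\[
\sP W=(\tau^{-1}Z,\tau^{-1}\nabla Z,\partial_tZ,\nabla\partial_tZ)\in\cO^{3\alpha/2-C_k}.
\]
The claim follows from $(1-\sS_{1/2})W\equiv2\Re\sP W$.
\end{proof}

\begin{prop}\label{prop:main}
There are an integer $J=J(k)$ and an absolute constant $C_0$ such that the following holds under {\rm(A1)} and {\rm(A2)}.
For all large $n$, the solution satisfies \eqref{main:1} with $C=C_0kB_n$, it satisfies \eqref{main:2}, and it satisfies \eqref{boot} with both right hand sides halved.
\end{prop}
\begin{proof}
By \eqref{boot}, $|\partial_t^{J+1}Y|\leqslant\ep^{-1}$. Lemma \ref{lemm:order} gives $\partial_t^{J+1}W\in\cO^{-1-3\kappa}$. By Lemma \ref{lemm:mult} (1),
\[
(1-\sS_{1/2})W\in\cO^{\alpha_0},\qquad \alpha_0=\tfrac12(J+1)-1-3\kappa.
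\]
Choose $J$ so that $\alpha_0>2C_k$, with $C_k\geqslant0$ from Lemma \ref{lemm:action}. The iterates of $\alpha\mapsto3\alpha/2-C_k$ starting from $\alpha_0$ tend to infinity. Hence $(1-\sS_{1/2})W\equiv0$.
By \eqref{down}, $W\equiv\sS_{3\beta_0}W$, so $W$ is $3\beta_0$-slow.

We evaluate at $t=t_0$, where $\partial_t^jv=D_t^ju$ and $\partial_t^jV=\nabla D_t^ju$. The number $\beta_0$ was arbitrary, so for every $j$ and $\delta>0$,
\begin{equation}\label{slow}
\sup_t\|D_t^ju\|_{W^{1,\infty}}\leqslant\ep^{-\delta}\qquad\text{for large }n.
\end{equation}
The momentum equation says that
\[
\ep^{-2}\nabla Q'(\rho)=\nu\rho^{-1}\cL u+f-D_tu.
\]
By Lemma \ref{lemm:W} and \eqref{slow}, the right hand side is $O(\ep^{-\delta})$ in $W^{1,\infty}$. Since $\langle\rho\rangle=1$, we get $\|\rho-1\|_{W^{2,\infty}}=O(\ep^{2-\delta})$.
Similarly, \eqref{sys:2} at $t=t_0$ gives $\nabla(P'(\rho)\div u)=O(\ep^{2-\delta})$, because $N_4$ and $N_5$ are $3\beta_0$-slow. As $\div u$ vanishes somewhere, $\|\div u\|_{W^{1,\infty}}=O(\ep^{2-\delta})$. This proves \eqref{main:2}.

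The potential vorticity $q=\rho^{-1}\curl u$ satisfies
\begin{multline*}
\rho D_tq-\nu\mu(\Delta q+\nabla\log\rho\cdot\nabla q)\\
=\nu\mu\,q\,\Delta\log\rho+\nu(2\mu+\lambda)\nabla^\perp\rho^{-1}\cdot\nabla\div u+\curl f.
\end{multline*}
By the preceding bounds and $|q|\leqslant C\Lambda$, the first two terms on the right are together at most $\nu\ep^{3/2}$.
Since $\nu T=\Lambda$, the maximum principle gives
\[
\|q(t)\|_{L^\infty}\leqslant2\int_0^1\|\curl f\|_{L^\infty}\,dt+2\Lambda\ep^{3/2}\leqslant CB_n\qquad(t\leqslant T).
\]
For $t\geqslant T$ the same bound follows from \eqref{late}.
Now \eqref{log} with $s=\ep\ell$ and Lemma \ref{lemm:W} give $\|\nabla u\|_{L^\infty}\leqslant C_0kB_n\log(1/\ep)$. This proves \eqref{main:1}.

The last bound is $o(\Lambda)$ by (A1), and $\|\nabla a\|_{L^\infty}=O(\ep^{1-\delta})$. Together with \eqref{slow} for $j=J$, this halves the bounds in \eqref{boot}.
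\end{proof}

\section{Proof of the main results}\label{sec:pf}

\begin{proof}[Proof of Theorem \ref{thm:2}]
We prove the theorem with $C=C_0kB$. Suppose that, for some $k$, no $n$ has the stated property.
Then for each $n$ there is $B_n$ for which counterexamples exist with arbitrarily small $\ep$. We choose one, $(\ep_n,\nu_n,f_n)$, with $\ep_n\leqslant1/n$ and $B_n\leqslant\log\log(1/\ep_n)$. Thus (A1) holds.

Let $\Gamma_n$ be the set of $\theta\in[0,1]$ for which the solution with force $\theta f_n$ satisfies (A2). Clearly $0\in\Gamma_n$.
For all large $n$, the conclusions of Proposition \ref{prop:main} hold for \emph{every} $\theta\in\Gamma_n$. Otherwise a sequence of exceptions would contradict that proposition.
Fix such an $n$, so large that Lemma \ref{lemm:Sob} applies for all $m\leqslant2J+3$.

The set $\Gamma_n$ is closed. Indeed, by continuous dependence, the solution for a limit point satisfies \eqref{boot} on its lifespan. It is then global by Lemmas \ref{lemm:Sob} and \ref{lemm:LWP}.

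The set $\Gamma_n$ is also open in $[0,1]$. For $t>1$, $D_t^Ju$ is a polynomial without constant term in the spatial derivatives of $(a,u)$ of orders $1$ to $2J$, with coefficients smooth in $\rho$.
So there is $T_1>1$ such that, for $t\geqslant T_1$, the bounds \eqref{Sob} with $m\leqslant2J+3$ imply \eqref{boot} with the right hand sides halved.
Let $\theta\in\Gamma_n$. Its solution satisfies the halved bounds, so for $\theta'$ near $\theta$ the solution exists on $[0,T_1]$ and satisfies \eqref{boot} strictly there.
After $T_1$, Lemma \ref{lemm:Sob} applies as long as the first inequality in \eqref{boot} holds, and it improves both inequalities. Hence $\theta'\in\Gamma_n$.

Therefore $1\in\Gamma_n$. The solution with force $f_n$ is global and satisfies \eqref{main:1} and \eqref{main:2}, contrary to the choice of $f_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $n$ be given by Theorem \ref{thm:2}, and let the data be prepared to order $n'=n+4$. We show that they can be reached from rest by a controlled force.

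For the local solution, put $r=\ep^{-2}(\rho-1)$ and $w=\mathbb{P}(\rho u)$. The mass equation gives
\begin{equation}\label{extend}
\rho=1+\ep^2r,\qquad \rho u=w+\ep^2\nabla(-\Delta)^{-1}\partial_tr.
\end{equation}
We extend $(r,w)$ to $t<0$ by Borel's series
\[
(r,w)(t)=\sum_{j\geqslant0}\frac{t^j}{j!}\,\chi(L_jt)\,\partial_t^j(r,w)(0).
\]
We take $L_j=4$ for $j\leqslant n'$. For $j>n'$ we take $L_j\geqslant4$ so large that the series converges in $C^\infty$ and these terms have total $C^{n'-1}$ norm at most one.
The extension is smooth across $t=0$ and vanishes for $t\leqslant-1/2$. For $t\leqslant0$ it is bounded in $C^{n'-1}$ in terms of $B$ and $n$. Also $\langle r\rangle=0$ and $\div w=0$.

Define $(\rho,u)$ for $t<0$ by \eqref{extend}. Then the mass equation holds, and the momentum equation holds with
\[
f=D_tu+\rho^{-1}P'(\rho)\nabla r-\nu\rho^{-1}\cL u.
\]
This force is smooth and supported in $[-1/2,0]\times\T$. For small $\ep$, its $C^n$ norm is bounded in terms of $B$ and $n$.
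Theorem \ref{thm:2}, after a shift in time, and uniqueness complete the proof.
\end{proof}

For completeness we construct prepared data, following \cite{Kr}.

\begin{lemm}\label{lemm:data}
Let $n\geqslant1$ and let $w_0$ be smooth and divergence free. There is $B$ such that, for all small $\ep$ and all $\nu\in(0,1]$, there are data prepared to order $n$ with bound $B$ and with $\mathbb{P}u_0=w_0$.
They remain so if $(\ep^{-2}(\rho_0-1),u_0)$ is changed by a smooth function of size $O(\ep^{2n})$ in $C^{3n}$ and $\langle\rho_0\rangle=1$ is kept, with $B$ depending on the implied constant.
\end{lemm}
\begin{proof}
In terms of $r=\ep^{-2}(\rho-1)$, the system with $f=0$ is
\[
\div u=-\ep^2\big(\partial_tr+\div(ru)\big),\qquad
\partial_tu+\nabla r=-u\cdot\nabla u+\nu\cL u+\ep^2\mathcal R,
\]
where $\mathcal R$ is a smooth function of $(\ep^2,\nu,r,\nabla r,\nabla^2u)$.
We solve it by a formal series $\sum_i\ep^{2i}(r_i,u_i)$, where each $(r_i,u_i)$ is a formal power series in $t$.
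The first equation determines $\mathbb{Q}u_i$ from the terms of lower index.
The $\mathbb{P}$ part of the second determines the Taylor coefficients of $\mathbb{P}u_i$ successively, from the initial value $w_0$ for $i=0$ and zero for $i\geqslant1$.
Its $\mathbb{Q}$ part determines $r_i$, with mean zero. All coefficients are smooth, uniformly in $\nu$.

As data we take the terms with $i\leqslant n$ at $t=0$, possibly perturbed as in the statement. Computing a time derivative from the equations costs at most a factor $\ep^{-2}$ and two spatial derivatives.
By induction on $j\leqslant n$, the true $j$-th time derivative at $t=0$ differs from that of the truncated series by $O(\ep^{2n-2j})$ in $C^{3n-2j}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $R$ solve $R'=R/\sqrt{P'(R)}$ with $R(0)=1$. The pair $(\widetilde\rho,\widetilde u)=(R(\ep\varphi),(\varphi,0))$, with $\varphi=\varphi(t,x_1)$, solves \eqref{eq:NS} with $\nu=0$ and $f=0$ if
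\[
\partial_t\varphi+s(\varphi)\partial_1\varphi=0,\qquad s(\varphi)=\varphi+\ep^{-1}\sqrt{P'(R(\ep\varphi))}.
\]
Choose $\varphi(0)$ so that $\widetilde\rho(0)=1+\ep^{2n+2}\sin2\pi x_1$. By Lemma \ref{lemm:data} with $w_0=0$, these data are prepared to order $n$.

Since $s'=1+P''(1)/2+o(1)$ is bounded away from zero, the method of characteristics gives a blow-up time $T_*\sim\ep^{-2n-1}$, with
\[
\|\partial_1\varphi(t)\|_{L^\infty}\sim(T_*-t)^{-1},\qquad
\|\partial_1^2\varphi(t)\|_{L^\infty}\leqslant CT_*^2(T_*-t)^{-3}.
\]
Suppose that the viscous solution with the same data is global and obeys the bounds in the proposition. The relative energy (see \cite{FJN})
\[
\mathcal E=\int\Big(\tfrac12\rho|u-\widetilde u|^2+\ep^{-2}\big(Q(\rho)-Q(\widetilde\rho)-Q'(\widetilde\rho)(\rho-\widetilde\rho)\big)\Big)dx
\]
satisfies $\mathcal E(0)=0$ and
\[
\mathcal E'\leqslant C\|\nabla\widetilde u\|_{L^\infty}\mathcal E+C\nu\|\nabla^2\widetilde u\|\,\mathcal E^{1/2}.
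\]
At the time $t_1=T_*-\ep$, Gronwall's inequality gives $\|(u-\widetilde u)(t_1)\|\leqslant\nu\ep^{-C_1}$, with $C_1$ depending only on $n$.

On the other hand, $|\partial_1\varphi(t_1)|\geqslant c/\ep$ on an interval whose length is a power of $\ep$, whereas $|\nabla u|\leqslant\ep^{-1/2}$. So $\|(u-\widetilde u)(t_1)\|\geqslant\ep^{C_2}$, with $C_2$ depending only on $n$.
This is a contradiction if $\nu=\ep^k$ with $k>C_1+C_2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} D. G. Andrews and M. E. McIntyre, \emph{On wave-action and its relatives}, J. Fluid Mech. \textbf{89} (1978), 647--664.
\bibitem{BKM} J. T. Beale, T. Kato and A. Majda, \emph{Remarks on the breakdown of smooth solutions for the 3-D Euler equations}, Comm. Math. Phys. \textbf{94} (1984), 61--66.
\bibitem{BGG} G. Benettin, L. Galgani and A. Giorgilli, \emph{Realization of holonomic constraints and freezing of high frequency degrees of freedom in the light of classical perturbation theory. II}, Comm. Math. Phys. \textbf{121} (1989), 557--601.
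\bibitem{Bo} J.-M. Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup. \textbf{14} (1981), 209--246.
\bibitem{BG} F. P. Bretherton and C. J. R. Garrett, \emph{Wavetrains in inhomogeneous moving media}, Proc. Roy. Soc. London A \textbf{302} (1968), 529--554.
\bibitem{Ch} J.-Y. Chemin, \emph{R\'egularit\'e de la trajectoire des particules d'un fluide parfait incompressible remplissant l'espace}, J. Math. Pures Appl. \textbf{71} (1992), 407--417.
\bibitem{Dan00} R. Danchin, \emph{Global existence in critical spaces for compressible Navier--Stokes equations}, Invent. Math. \textbf{141} (2000), 579--614.
\bibitem{Dan02R} R. Danchin, \emph{Zero Mach number limit in critical spaces for compressible Navier--Stokes equations}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002), 27--75.
\bibitem{Dan02T} R. Danchin, \emph{Zero Mach number limit for compressible flows with periodic boundary conditions}, Amer. J. Math. \textbf{124} (2002), 1153--1219.
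\bibitem{DM} R. Danchin and P. B. Mucha, \emph{Compressible Navier--Stokes system: large solutions and incompressible limit}, Adv. Math. \textbf{320} (2017), 904--925.
\bibitem{FJN} E. Feireisl, B. J. Jin and A. Novotn\'y, \emph{Relative entropies, suitable weak solutions, and weak-strong uniqueness for the compressible Navier--Stokes system}, J. Math. Fluid Mech. \textbf{14} (2012), 717--730.
\bibitem{Fu} M. Fujii, \emph{Low Mach number limit of the global solution to the compressible Navier--Stokes system for large data in the critical Besov space}, Math. Ann. \textbf{388} (2024); arXiv:2210.08743.
\bibitem{HL} T. Hagstrom and J. Lorenz, \emph{All-time existence of classical solutions for slightly compressible flows}, SIAM J. Math. Anal. \textbf{29} (1998), 652--672.
\bibitem{Ho} D. Hoff, \emph{The zero-Mach limit of compressible flows}, Comm. Math. Phys. \textbf{192} (1998), 543--554.
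\bibitem{Ka} S. Kawashima, \emph{Systems of a hyperbolic-parabolic composite type, with applications to the equations of magnetohydrodynamics}, Thesis, Kyoto University, 1983.
\bibitem{KM} S. Klainerman and A. Majda, \emph{Singular limits of quasilinear hyperbolic systems with large parameters and the incompressible limit of compressible fluids}, Comm. Pure Appl. Math. \textbf{34} (1981), 481--524.
\bibitem{Kr} H.-O. Kreiss, \emph{Problems with different time scales for partial differential equations}, Comm. Pure Appl. Math. \textbf{33} (1980), 399--439.
\bibitem{LWZ} M. Li, C. Wang and Z. Zhang, \emph{Nonlinear stability of 2-D Couette flow for the compressible Navier--Stokes equations at high Reynolds number}, arXiv:2508.07291.
\bibitem{MN} A. Matsumura and T. Nishida, \emph{The initial value problem for the equations of motion of viscous and heat-conductive gases}, J. Math. Kyoto Univ. \textbf{20} (1980), 67--104.
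\bibitem{XZ} L. Xu and X. Zhong, \emph{Scaling-invariant conditions for two-dimensional compressible Navier--Stokes equations}, arXiv:2611.30606.
\bibitem{ZF} V. Zheligovsky and U. Frisch, \emph{Time-analyticity of Lagrangian particle trajectories in ideal fluid flow}, J. Fluid Mech. \textbf{749} (2014), 404--430.
\end{thebibliography}
\end{document}
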